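\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}

\title[Regularity of Hypersurfaces of Prescribed Curvature]{Optimal Regularity Criteria for Lipschitz Hypersurfaces with Prescribed Curvature in Hyperbolic and Euclidean Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Lipschitz viscosity solution of the prescribed $k$th Weingarten curvature equation is smooth if it lies in $W^{2,k(k-1)/2}$, or in $C^{1,\alpha}$ with $\alpha>1-2/k$, or if its singular set has zero $(n-k+1)$-dimensional measure. The singular set always has zero $(n-1)$-dimensional measure. No convexity is assumed, and for $k\geq3$ all four exponents are optimal.
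\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the interior regularity of weak solutions to the prescribed Weingarten curvature equation. We realize hyperbolic space as
\[ \mathbb{H}^{n+1}=\{(x,z)\in\R^n\times\R \mid z>0\},\qquad ds^2=z^{-2}(|dx|^2+dz^2). \]
Fix $2\leq k\leq n$, an open set $\Omega\subset\R^n$ and a positive function $\psi\in C^\infty(\mathbb{H}^{n+1})$. We consider vertical graphs $z=u(x)$ which satisfy
\begin{equation}\label{main}
\sigma_k^{1/k}(\kappa[u])=\psi(x,u)\quad\mbox{in }\Omega.
\end{equation}
Here $\kappa[u]$ is the vector of principal curvatures for the upward normal, and $\sigma_k$ is the $k$th elementary symmetric function. A $C^2$ function is \emph{admissible} where its curvature vector lies in the cone $\Gamma_k=\{\sigma_1>0,\ldots,\sigma_k>0\}$. A continuous function $u$ is a \emph{viscosity solution} if, at the point of contact, every $C^2$ function touching $u$ from above is admissible and satisfies \eqref{main} with $\geq$, and every admissible one touching $u$ from below satisfies \eqref{main} with $\leq$. The \emph{singular set} $S\subset\Omega$ consists of the points having no neighborhood on which $u$ is $C^\infty$.

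Locally Lipschitz viscosity solutions are what existence theory produces when curvature estimates are missing. Trudinger \cite{Tr90} obtained them for the Dirichlet problem in $\R^{n+1}$. Sui and Sun \cite{SS} obtained them for the asymptotic Plateau type problem, in which $u=0$ on $\partial\Omega$, and asked how regular they are. Smooth solutions of the latter problem are known under additional hypotheses \cite{SS2,JJ}, and for constant $\psi$ over mean convex domains \cite{GS,MY,WB}. These results depend on information at the boundary.

The difficulty in the interior is that for $k\geq3$ singular solutions exist, as shown by Pogorelov \cite{Po} and Urbas \cite{U90}. Their examples are modelled on the power $2-2/k$ of the distance to a plane of dimension $n-k+1$. Our first result says that no singularity is milder or smaller than this one.

\begin{thm}\label{T1}
Let $u$ be a locally Lipschitz viscosity solution of \eqref{main}. Then $u\in C^\infty(\Omega)$ if any one of the following conditions holds:
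\begin{enumerate}[(i)]
\item $u\in W^{2,p}_{loc}(\Omega)$ with $p=k(k-1)/2$;
\item $u\in C^1(\Omega)$ and $|Du(x)-Du(y)|=o(|x-y|^{1-2/k})$ locally uniformly as $|x-y|\to0$, for instance $u\in C^{1,\alpha}_{loc}(\Omega)$ with $\alpha>1-2/k$;
\item $\Hm^{n-k+1}(S)=0$.
\end{enumerate}
\end{thm}

\emph{This theorem and all the results below hold equally for graphs in $\R^{n+1}$.} No monotonicity of $\psi$ in $u$ is required.

For the Monge--Amp\`ere equation, which corresponds to $k=n$, criteria of this kind are due to Urbas \cite{U88}, Caffarelli \cite{Ca} and, at the critical Sobolev exponent, Collins--Mooney \cite{CM}. Their proofs rest on convexity. For the curvature equation with general $k$, Urbas \cite{U00,U03} bounded the curvature by an $L^p$ norm of the mean curvature, with exponents that grow with the dimension ($p>kn/2$ in \cite{U00}). For the H\"older threshold in the case of Hessian equations, see Jin--Liu--Zhang \cite{JLZ}. As far as we know, each part of Theorem \ref{T1} is new for $3\leq k<n$, also in Euclidean space.

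Part (iii) comes from a two-sided bound which needs no extra assumption.

\begin{thm}\label{T2}
Let $u$ be a locally Lipschitz viscosity solution of \eqref{main}.
\begin{enumerate}[(a)]
\item $\Hm^{n-1}(S)=0$, and $u\in W^{2,1}_{loc}(\Omega)$.
\item If $x\in S$, $\overline{B_r(x)}\subset\Omega$ and $|Du|\leq N_0$ in $B_r(x)$, then
\[ \Hm^{n-k+1}(S\cap B_r(x))\geq c\,r^{n-k+1},\qquad c=c(n,k,N_0)>0. \]
\item No nonempty compact subset of $S$ is relatively open in $S$. In particular, a solution which is smooth outside a compact subset of $\Omega$ is smooth in $\Omega$.
\end{enumerate}
\end{thm}

Statement (a) was proved by Mooney \cite{Mo} for the Monge--Amp\`ere equation, and by Hu \cite{Hu} for convex solutions of the $k$-Hessian equation. When $k=2$, statements (a) and (b) force $S=\emptyset$. In particular the weak solutions of \cite{SS} are then smooth in every dimension. The interior estimate for graphs of constant scalar curvature in $\R^{n+1}$ was proved recently by Qiu--Yan \cite{QY}, after \cite{GQ,FS} and the work of Li--Wu \cite{LW} on the Hessian equation. It is contained in the following a priori form of our results.

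\begin{cor}\label{C1}
Let $u\in C^\infty(B_1)$ be an admissible solution of \eqref{main} with $|Du|\leq M$, whose graph lies in a compact subset $D$ of the ambient space. Suppose that $\|\sigma_1(\kappa[u])\|_{L^{k(k-1)/2}(B_1)}\leq M$, or that $[Du]_{C^\alpha(B_1)}\leq M$ for some $\alpha>1-2/k$, or that $k=2$. Then $\sup_{B_{1/2}}|\kappa[u]|\leq C(n,k,\psi,D,M,\alpha)$.
\end{cor}

The constant here is obtained by compactness. None of the exponents above can be improved.

\begin{thm}\label{T3}
Let $3\leq k\leq n$ and $\delta>0$. On small balls there are Lipschitz viscosity solutions $u_1$, $u_2$ of equations \eqref{main} with analytic positive $\psi$ such that
\begin{enumerate}[(a)]
\item $u_1\in C^{1,1-2/k}\cap W^{2,p}$ for all $p<k(k-1)/2$, and its singular set is a disc of dimension $n-k+1$;
\item the singular set of $u_2$ has Hausdorff dimension greater than $n-1-\delta$.
\end{enumerate}
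\end{thm}

These examples adapt those of Pogorelov and Mooney. They are local, and we do not claim that the complete graphs of \cite{SS} can be singular.

The proofs face an obstacle which is absent for Hessian equations. Admissibility depends nonlinearly on the gradient, so we can neither interpolate linearly between two solutions nor mollify one. In place of interpolation we approximate $u$ by a monotone family of smooth graphs with curvature $e^t\psi$. The set $S$ turns out to be the set where the limiting family does not move. The speed of the family is a positive supersolution of the Jacobi equation. A stability inequality for it gives Theorem \ref{T2}(a), and the maximum principle gives (b) and (c).

In place of mollification we use the function
\[ \K(x)=\max_y\frac{2\big(u(y)-u(x)-Du(x)\cdot(y-x)\big)+Ar^2}{|y-x|^2+r^2}, \]
which measures curvature on scales larger than $r$. It is suggested by the noncollapsing arguments of Andrews \cite{An} and Andrews--Langford--McCoy \cite{ALM}. Our main estimate, Proposition \ref{twopoint}, is a differential inequality for $\K$ with constants independent of $r$. It contains a positive term which accounts for the exponent $1-2/k$. The Sobolev exponent then arises by combining this exponent with the dimension $n-k+1$.

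Sections 2 and 3 contain gradient and curvature estimates for smooth solutions. The approximating family is built in Section 4, and Theorem \ref{T2} is proved in Section 5. Sections 6 and 7 give Theorem \ref{T1} and Corollary \ref{C1}, and Section 8 gives the examples.

\section{Interior gradient estimate}

\subsection{Preliminaries}

Throughout, $m=n-k+1$ and $\one=(1,\ldots,1)$. To treat both ambient spaces together we use the metric
\begin{equation}\label{metric}
\bar g=\phi^{-2}(|dx|^2+dz^2),\qquad \phi=1+\tau z,\quad 0\leq\tau\leq1,
\end{equation}
of constant curvature $-\tau^2$. As in \cite{Tr90} we regularize the operator. For $0\leq\mu\leq1$ let
\[ f(\kappa)=f^\mu(\kappa)=\sigma_k^{1/k}\big(\kappa+\mu\sigma_1(\kappa)\one\big),\qquad
\Gamma^\mu=\{\kappa\mid\kappa+\mu\sigma_1(\kappa)\one\in\Gamma_k\}. \]
Then $\Gamma_k\subset\Gamma^\mu\subset\Gamma_1$ and $f^\mu\geq f^0$ on $\Gamma_k$. The function $f$ is symmetric, concave and homogeneous of degree one. Order $\kappa_1\geq\cdots\geq\kappa_n$, and put
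\[ f_i=\frac{\partial f}{\partial\kappa_i},\qquad \F=\sum f_i,\qquad \N=\sum f_i\kappa_i^2. \]
For a symmetric matrix $M$ with eigenvalues in $\overline{\Gamma^\mu}$, let $F(M)$ be the value of $f$ at these eigenvalues. Concavity and homogeneity give
\begin{equation}\label{conc}
\sum f_i(\kappa)M_{ii}\geq F(M)\geq0.
\end{equation}
We also have
\begin{equation}\label{LT}
0<f_1\leq\cdots\leq f_n,\qquad \F\geq1,\qquad f_i\geq c_0(n,k)\F\quad\mbox{for }i\geq k.
\end{equation}
For $\mu=0$ the last inequality is that of Lin--Trudinger \cite{LT}, and the general case follows by the chain rule.

In this section and the next, $U$ is a smooth function on a subset of $B_3$ with
\begin{equation}\label{eqU}
f(\kappa[U])=\Psi(x,U),\quad \kappa[U]\in\Gamma^\mu,\quad |DU|\leq N,\quad \tfrac12\leq\phi(U)\leq2.
\end{equation}
Positive constants $c$, $C$ depend on $n,k,N,\inf\Psi>0$ and $\|\Psi\|_{C^2}$, but not on $\mu$. Set
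\[ w=\sqrt{1+|DU|^2},\quad \omega=1/w,\quad \tilde g=I+DU\otimes DU,\quad b=\tau/\phi,\quad \tilde\Psi=\Psi/\phi. \]
At a given point choose a $\tilde g$-orthonormal basis $\xi_i$ of $\R^n$ with $D^2U(\xi_i,\xi_l)=\lambda_i\delta_{il}$ and $\lambda_1\geq\cdots\geq\lambda_n$. For a function $v$ we write $v_i=Dv\cdot\xi_i$, and for a vector we write $d=\sum d^i\xi_i$. Note that $|\xi_i|\leq1$ and $|U_i|\leq1$. The principal curvatures are $\kappa_i=\omega\phi(\lambda_i+b)$, so
\begin{equation}\label{eqlam}
f(\lambda+b\one)=w\tilde\Psi,\qquad \sum f_i\lambda_i=w\tilde\Psi-b\F.
\end{equation}
The derivative of $\tilde g$ in a direction $d$, evaluated at $(\xi_i,\xi_i)$, is $2U_i\lambda_id^i$. Hence differentiation of the equation gives
\begin{equation}\label{diff}
\begin{aligned}
\sum f_iD^3U(\xi_i,\xi_i,d)={}&2\sum f_i\lambda_i^2U_id^i+\omega\tilde\Psi\,D^2U(DU,d)\\
&-b'(U)(DU\cdot d)\F+w\,D\tilde\Psi\cdot(d,DU\cdot d).
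\end{aligned}
\end{equation}
Our basic linear operator is
\[ Lv=\sum f_iD^2v(\xi_i,\xi_i)-\omega\tilde\Psi\,DU\cdot Dv. \]

Let $\nabla$, $h_{ij}$ and $\mathbf n$ be the connection, second fundamental form and upward unit normal of the graph in the metric $\bar g$. The vectors $\phi\xi_i$ lift to an orthonormal principal frame, and $\nabla_iv=\phi v_i$. The formula for the Hessian under a conformal change gives
\begin{equation}\label{DF}
\Delta_Fv:=\sum f_i\nabla_{ii}v=\phi^2Lv+2\tau\sum f_iU_i\nabla_iv.
\end{equation}
Under a variation with normal velocity $v\mathbf n$, the derivative of $f-\Psi$ is
\[ Jv=\Delta_Fv+(\N-\tau^2\F-\mathbf n\Psi)v. \]
By \eqref{DF}, $\Delta_F(v/\phi)=\phi Lv+v\Delta_F(1/\phi)$. Taking $v=\phi$ and using $LU=\omega\tilde\Psi-b\F$, we find $\phi\Delta_F(1/\phi)=\tau^2\F-\tau\omega\Psi$. Therefore
\begin{equation}\label{JL}
\phi J(v/\phi)=\phi^2Lv+(\N-\tau\omega\Psi-\mathbf n\Psi)v.
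\end{equation}

Suppose that an ambient vector field satisfies $\bar\nabla Y=\vartheta\,\mathrm{Id}$, and let $\eta=\bar g(Y,\mathbf n)$. Then $\nabla_i\eta=-h_{il}Y^l$, and the Codazzi equation gives $\Delta_F\eta=-Y^\top\Psi-\vartheta\Psi-\N\eta$. That is,
\begin{equation}\label{JY}
J\eta=-\vartheta\Psi-Y\Psi-\tau^2\F\eta.
\end{equation}
For $Y=\partial_z$ we have $\vartheta=-b$ and $\eta=\omega/\phi$, and we obtain
\begin{equation}\label{omega}
\phi^2L\omega\leq-\omega\N+C,\qquad \nabla_i\omega=(\tau\omega-\kappa_i)U_i.
\end{equation}

We shall twice compare the curvatures at two points with different gradients. The following choice of frames produces errors which carry the correct weights $f_i$.

\begin{lemma}\label{frames}
Let $q\in\R^n$ with $|DU+q|\leq N$, and put $q_i=q\cdot\xi_i$, $\pi_i^2=\sum_{l\geq i}q_l^2$. There is a basis $\hat\xi_i=\xi_i+\delta_i$, orthonormal for $\hat g=I+(DU+q)\otimes(DU+q)$, such that
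\[ |\delta_i|\leq C\pi_i,\qquad |\tilde g(\delta_i,\xi_i)+U_iq_i|\leq C\pi_i^2. \]
Moreover $\sum f_i\pi_i^2\leq n\sum f_iq_i^2$.
\end{lemma}

\begin{proof}
Apply the Gram--Schmidt process for $\hat g$ in the order $\xi_n,\ldots,\xi_1$. Then $\hat\xi_i$ is a combination of $\xi_i,\ldots,\xi_n$ whose coefficients are smooth functions of the Gram matrix
\[ \hat g(\xi_l,\xi_s)=\delta_{ls}+U_lq_s+U_sq_l+q_lq_s,\qquad l,s\geq i. \]
This matrix is bounded, uniformly positive definite, and within $C\pi_i$ of the identity. Thus $|\delta_i|\leq C\pi_i$ and $|q\cdot\delta_i|\leq C\pi_i^2$. The second bound follows by expanding
\[ 1=\tilde g(\hat\xi_i,\hat\xi_i)+2(DU\cdot\hat\xi_i)(q\cdot\hat\xi_i)+(q\cdot\hat\xi_i)^2. \]
The last assertion holds because $f_i\leq f_l$ for $i\leq l$.
\end{proof}

\subsection{Gradient estimate relative to a plane}

Let $\ell$ be affine with $|D\ell|\leq N$, and put $v=U-\ell$, $\zeta=|Dv|^2$. By \eqref{diff} with $d=Dv$ and $|D^2U\xi_i|\geq|\lambda_i|$,
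\begin{equation}\label{zeta}
\begin{aligned}
L\zeta&\geq2\sum f_i\lambda_i^2+2\sum f_i\lambda_iU_i\zeta_i-C|Dv|\F\\
&\geq\sum f_i\lambda_i^2-\sum f_i\zeta_i^2-C|Dv|\F.
\end{aligned}
\end{equation}
In particular the bounded function $W=e^{|DU|^2}$ satisfies
\begin{equation}\label{W}
LW\geq\sum f_i\lambda_i^2-C\F.
\end{equation}
The next lemma follows the method of Korevaar \cite{Ko} and Wang \cite{WX}.

\begin{lemma}\label{grad}
Let $U$ be admissible and satisfy \eqref{eqU} on $\overline{B_{2s}(x_0)}$, where $s\leq1/2$. Then
\[ \sup_{B_s(x_0)}|DU-D\ell|\leq Cs+Cs^{-n-1}\int_{B_{2s}(x_0)}|U-\ell|. \]
\end{lemma}

\begin{proof}
We first show that for $B_r(x_1)\subset B_{2s}(x_0)$,
\begin{equation}\label{grad1}
|Dv(x_1)|\leq CM/r,\qquad M=r^2+\sup_{B_r(x_1)}|v|.
\end{equation}
Consider the test function $\ln\zeta+2\ln\eta+\varphi(v)$, where $\eta=1-|x-x_1|^2/r^2$, $\varphi(v)=\theta(2+v/M)^2$ and $\theta>0$ is small. At its maximum,
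\begin{equation}\label{grad2}
\zeta_i/\zeta=-\varphi'v_i-2\eta_i/\eta.
\end{equation}
It suffices to exclude that $\eta|Dv|\geq AM/r$ there, for a large constant $A$. Suppose that this holds. Since $\zeta\leq C$ and $|Lv|\leq C\F$, \eqref{zeta} and \eqref{grad2} give
\[ 0\geq(\varphi''-C\varphi'^2)\sum f_iv_i^2-C\F\Big(\frac1{r^2\eta^2}+\frac1M+\frac1{|Dv|}\Big). \]
Fix $\theta$ so that $\varphi''-C\varphi'^2\geq\theta/M^2$. As $M\geq r^2$ and $|Dv|\geq r$, we get
\begin{equation}\label{grad3}
\sum f_iv_i^2\leq CA^{-2}\F\zeta.
\end{equation}
Write $Dv=\sum v^i\xi_i$, so that $\zeta=\sum v^iv_i$ and $\zeta_i=2\lambda_iv^i$. Choose $i$ with $v^iv_i\geq\zeta/n$. Then $|v_i|$ and $|v^i|$ are comparable to $|Dv|$, while $|\eta_i/\eta|\leq C|Dv|/(AM)$. For large $A$, \eqref{grad2} implies $\lambda_i\leq-c\zeta/M\leq-cA^2$, hence $\kappa_i<0$. A vector in $\Gamma_k$ has at least $k$ positive entries, so $i>k$ and $f_i\geq c_0\F$. This contradicts \eqref{grad3} and proves \eqref{grad1}.

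Now let $x_1$ maximize $(2s-|x-x_0|)^n|v(x)|$, and put $r=2s-|x_1-x_0|$. On $B_{r/2}(x_1)$ we have $|v|\leq2^n|v(x_1)|$. If $|v(x_1)|\geq s^2$, then \eqref{grad1} shows that $|v|\geq|v(x_1)|/2$ on $B_{cr}(x_1)$. In either case $r^n|v(x_1)|\leq Cs^{n+2}+C\int_{B_{2s}(x_0)}|v|$. This bounds $|v|$ on $B_{3s/2}(x_0)$, and another use of \eqref{grad1} finishes the proof.
\end{proof}

\section{Pogorelov type curvature estimate}

The estimate of this section goes back to Chou--Wang \cite{CW} and Sheng--Urbas--Wang \cite{SUW}. The use of a test function on a pair of graphs, which allows any admissible comparison graph, is due to Qiu--Yan \cite{QY} for $k=2$ and was extended to general $k$ by Zhou \cite{Zh}. We need a version for the metric \eqref{metric} which is uniform in $\mu$.

\begin{prop}\label{pog}
Let $B\subset B_3$ be a ball, and let $U,V\in C^\infty(\overline B)$ both satisfy the last two bounds in \eqref{eqU}. Suppose that $\kappa[V]\in\overline{\Gamma^\mu}$, that $V\leq U$ on $\partial B$, and that $U$ satisfies \eqref{eqU} in $\{V>U\}$. Then for every $\delta\in(0,1)$,
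\[ |\kappa[U]|\leq C(\delta)\quad\mbox{on }\{V-U\geq\delta\}. \]
\end{prop}

\begin{proof}
Constants may now depend on $\delta$. On $\overline B\times\overline B$ let
\[ \eta(x,y)=V(y)-U(x)-\frac{N^2}{\delta}|x-y|^2-\frac\delta2. \]
Then $\eta\leq C$. Where $\eta\geq0$ we have $V-U\geq\delta/4$ at both $x$ and $y$, so both points are interior. Fix $a>0$ with $\omega\geq2a$, and consider the test function
\[ \ln\kappa_1(x)-\ln(\omega(x)-a)+\beta\ln\eta(x,y)+A|x|^2, \]
where $A$ and $\beta$ are large constants to be chosen. Let $(x_0,y_0)$ be its maximum point in $\{\eta>0\}$. Since $|\kappa_i|\leq n\kappa_1$, it suffices to bound $\eta\kappa_1$ there. We may assume $\kappa_1\geq1$.

At this point $D_y\eta=0$, so $D_x\eta=q:=DV(y_0)-DU(x_0)$. Take $\hat\xi_i$ from Lemma \ref{frames}, and let $y$ be the affine function of $x$ which maps $x_0$ to $y_0$ and has differential $\xi_i\mapsto\hat\xi_i$. Then $\eta$ becomes a function of $x$ with $\eta_i=q_i$ at $x_0$. By \eqref{conc},
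\[ \sum f_iD^2V(\hat\xi_i,\hat\xi_i)\geq-b(V(y_0))\F\geq-b(U(x_0))\F, \]
because $b$ is nonincreasing. With \eqref{eqlam} and Lemma \ref{frames} this gives
\begin{equation}\label{pog1}
L\eta\geq-C-C\sum f_i|\delta_i|^2\geq-C-C\sum f_i\eta_i^2.
\end{equation}

Extend the principal frame at $x_0$ by parallel transport along geodesics, and replace $\kappa_1$ by $h_{11}$ in the test function. Put
\[ X_i=\frac{\nabla_ih_{11}}{\kappa_1},\qquad S_i=\frac{\nabla_i\omega}{\omega-a},\qquad R_i=\beta\frac{\nabla_i\eta}{\eta}. \]
At the maximum, $|X_i-S_i+R_i|\leq CA$.

Let $I=\{i\mid f_i\kappa_1^2>25\N\}$. For $i\in I$ we have $f_i>25f_1$ and $|\kappa_i|<\kappa_1/5$. The standard formula for the second derivative of $F$, concavity and the Codazzi equation give
\[ -F^{ij,rs}\nabla_1h_{ij}\nabla_1h_{rs}\geq2\sum_{i\in I}\frac{f_i-f_1}{\kappa_1-\kappa_i}(\nabla_ih_{11})^2\geq\frac43\kappa_1\sum_{i\in I}f_iX_i^2. \]
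Differentiate the equation twice, and use $\nabla_{11}\Psi\geq-C\kappa_1$ and
\[ \nabla_{ii}h_{11}=\nabla_{11}h_{ii}+(\kappa_i\kappa_1-\tau^2)(\kappa_1-\kappa_i). \]
In view of \eqref{DF} we obtain
\[ \phi^2L\ln h_{11}\geq c\kappa_1-\N-C\F+\frac43\sum_{i\in I}f_iX_i^2-\sum f_i(X_i^2+2|X_i|). \]
By \eqref{omega}, $-\phi^2L\ln(\omega-a)\geq(1+a)\N+\sum f_iS_i^2-C$. Also $L|x|^2\geq c\F-C$. Combining these inequalities with \eqref{pog1} yields
\begin{equation}\label{pog2}
0\geq c\kappa_1-\frac{C\beta}\eta-CA+a\N+(cA-C)\F+\sum f_iE_i,
\end{equation}
where $E_i=S_i^2-X_i^2-2|X_i|-C\beta^{-1}R_i^2$ for $i\notin I$, and $E_i$ has the additional term $\frac43X_i^2$ for $i\in I$.

Fix $A$ with $cA-C\geq7$. Since $R_i^2\leq C(X_i^2+S_i^2+A^2)$, we can then fix $\beta$ so large that
\[ E_i\geq\tfrac16X_i^2-2|X_i|-1\geq-7\quad\mbox{for }i\in I. \]
From now on constants depend on $A$ and $\beta$. For $i\notin I$ we use $|X_i-S_i|\leq C/\eta$ and $|S_i|\leq C(|\kappa_i|+1)$ to get $E_i\geq-\frac a2\kappa_i^2-C\eta^{-2}$. For these indices $f_i\leq25\N/\kappa_1^2$. Thus \eqref{pog2} reduces to
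\[ 0\geq c\kappa_1-\frac C\eta+\Big(\frac a2-\frac{C}{\eta^2\kappa_1^2}\Big)\N, \]
and $\eta\kappa_1\leq C$ follows.
\end{proof}

\section{The approximating Dirichlet problem}

Let $u$ be a viscosity solution of \eqref{main} with Lipschitz constant $N_0$ near a point $x_*$. Move $(x_*,u(x_*))$ to the origin, dilate the coordinates by a large factor, and multiply the metric by a constant. For any prescribed $\varepsilon>0$ we may then assume that the metric is \eqref{metric}, that $u$ is a viscosity solution in $B_4$, and that
\begin{equation}\label{norm}
u(0)=0,\quad |Du|\leq N_0,\quad \tau+\psi+|D\ln\psi|\leq\varepsilon\ \mbox{ for }|(x,z)|\leq\varepsilon^{-1/2}.
\end{equation}
The number $\varepsilon$ will be fixed in terms of $n,k,N_0$. Since $\psi$ has no monotonicity and $u$ is only Lipschitz, we approximate $u$ through a penalized obstacle problem.

\subsection{Existence}

Put $\Lambda=N_0+1$, $N_1=7\Lambda+2$, and
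\[ u_0=\Lambda(|x|^2-4),\qquad \underline u=\max\{u,u_0\},\qquad \overline u=\underline u+(1-|x|^2)^+. \]
Then $\underline u=u$ on $\overline{B_1}$, and $\underline u=\overline u=5\Lambda$ on $\partial B_3$. For $j\geq4$ choose smooth functions $\overline u_j$ on $\overline{B_3}$ with $\overline u\leq\overline u_j\leq\overline u+1/j$ and $|D\overline u_j|\leq N_1$. Let $\beta_j$ be smooth and nondecreasing on $\R$, zero on $(-\infty,0]$, with $\beta_j(1/j)=n(n+1)(2\sup|D^2\overline u_j|+1)$. For $-1\leq t\leq1$ consider
\begin{equation}\label{P}
\left\{\begin{aligned}
f^\mu(\kappa[U])&=\Psi(x,U):=e^t\psi(x,U)+\beta_j(U-\overline u_j)&&\mbox{in }B_3,\\
U&=5\Lambda&&\mbox{on }\partial B_3.
\end{aligned}\right.
\end{equation}

We use the following classical fact. Let $U$ be smooth on a closed ball, constant on its boundary, and solve a Bellman equation
\[ \inf_\iota\{a_\iota^{il}(x,U,DU)D_{il}U+a_\iota(x,U,DU)\}=0 \]
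whose coefficients are elliptic and bounded in $C^2$, uniformly in $\iota$ and on bounded sets. Then a $C^1$ bound for $U$ implies a $C^{2,\alpha}$ bound up to the boundary for some $\alpha>0$. (The H\"older estimate for $DU$ is in \cite{Tr83,Kr}, and then \cite{Saf} applies.) By \eqref{conc}, equation \eqref{P} has this form when $\mu>0$: take the infimum of the supporting linear functions of $F$, after dividing each linear equation by the trace of its coefficient matrix. The normalized matrices have eigenvalues at least $\mu/(1+n\mu)$.

\begin{lemma}\label{exist}
Let $\varepsilon$ be sufficiently small. For all $j\geq4$ and $\mu\in(0,1]$, problem \eqref{P} has solutions $U=U_t$ with $\kappa[U]\in\Gamma^\mu$, smooth on $\overline{B_3}\times[-1,1]$, such that
\[ u_0\leq U\leq\overline u+2/j,\qquad |DU|\leq N:=6N_1,\qquad 0<-\partial_tU\leq C_0\quad\mbox{in }B_3. \]
The constant $C_0$ depends only on $n,k,N_0$.
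\end{lemma}

\begin{proof}
Let $D=\overline{B_3}\times[-5\Lambda-10,5\Lambda+10]$. For a point $P$, let $d_P$ be the $\bar g$-distance to $P$ and $Y_P=\tau^{-1}\sinh(\tau d_P)\bar\nabla d_P$, which means $(x,z)-P$ if $\tau=0$. Then $\bar\nabla Y_P=\cosh(\tau d_P)\mathrm{Id}$. We use the points $P=-R(e,1)$ with $e\in\R^n$, $|e|\leq1/(4N_1)$. Take $R$ large and then $\varepsilon$ small, so that $|R^{-1}Y_P-(e,1)|\leq1/(16N_1)$ on $D$. At each point of $D$, and for $q\in\R^n$, it follows that
\begin{equation}\label{cone}
\begin{aligned}
|q|\leq N_1&\ \Longrightarrow\ Y_P\cdot(-q,1)>0\mbox{ for all }P,\\
Y_P\cdot(-q,1)\geq0\mbox{ for all }P&\ \Longrightarrow\ |q|\leq N.
\end{aligned}
\end{equation}
The first implication gives $Y_P(z-\overline u_j)>0$. Hence, if $4R\varepsilon\leq1$,
\begin{equation}\label{mono}
\Psi+Y_P\Psi\geq\tfrac12e^t\psi\quad\mbox{on }D.
\end{equation}

Let $c_*=\Lambda(1+36\Lambda^2)^{-3/2}$, and assume $3\varepsilon<c_*$. A lower spherical cap of large fixed radius spanning $\partial B_3\times\{5\Lambda\}$ has slope at most $1$. For small $\varepsilon$ it solves $f^\mu=\Psi_0$ with a constant $\Psi_0\in(0,c_*)$. We apply the continuity method, first along the segment from $\Psi_0$ to the right side of \eqref{P} with $t=-1$, and then in $t$. Every right side $\Psi$ on this path is positive, satisfies $\Psi+Y_P\Psi>0$ on $D$, and is less than $c_*$ where $z\leq\overline u_j$.

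Put $\eta_P=\bar g(Y_P,\mathbf n)$. We claim that if a solution satisfies
\begin{equation}\label{closed}
|U|\leq5\Lambda+10,\qquad \eta_P\geq0\ \mbox{ for all }P,
\end{equation}
then these inequalities are strict on $\overline{B_3}$. At a positive maximum of $u_0-U$ we would have $\Psi<c_*$, whereas $D^2U\geq2\Lambda I$ and $|DU|\leq6\Lambda$ give $f^\mu\geq c_*$. At an interior maximum of $U+|x|^2$ all principal curvatures would be negative. Therefore
\[ u_0\leq U\leq5\Lambda+9-|x|^2. \]
In particular $|DU|\leq6\Lambda$ and $\eta_P>0$ on $\partial B_3$. By \eqref{JY}, $J\eta_P\leq-(\Psi+Y_P\Psi)<0$, so $\eta_P$ has no interior zero. This proves the claim.

Thus \eqref{closed} persists along the branch which starts at the cap. The positive strict supersolution $\eta_P$ shows that $J$ obeys the maximum principle and is invertible, so the implicit function theorem applies. By \eqref{cone}, $|DU|\leq N$. The classical estimate above and Schauder theory give compactness, and the branch continues to the end of the path.

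Differentiating in $t$, we see that $\hat\rho=-\omega\,\partial_tU/\phi$ satisfies
\begin{equation}\label{Jrho}
J\hat\rho=-e^t\psi\ \mbox{ in }B_3,\qquad\hat\rho=0\ \mbox{ on }\partial B_3.
\end{equation}
By \eqref{mono} and the maximum principle, $0<\hat\rho\leq2\eta_P$ in $B_3$. This gives $C_0$. Finally, at a positive maximum of $U-\overline u_j$ we have $\kappa_i\leq2\sup|D^2\overline u_j|+1$, hence $f^\mu\leq\beta_j(1/j)$. So $U-\overline u_j\leq1/j$.
\end{proof}

We now choose $\mu$. Fix $j$ and apply Proposition \ref{pog} with $V\equiv5\Lambda$. Since $U\leq5\Lambda-2$ on $\overline{B_1}$, the curvature is bounded near $\overline{B_1}$ independently of $\mu$ and $t$. By the Evans--Krylov and Schauder estimates, $U$ and $\hat\rho$ are bounded in $C^2(\overline{B_1})$, and $\kappa+\mu\sigma_1\one$ stays in a compact subset of $\Gamma_k$. Let $T^{il}=\partial\sigma_k/\partial h_{il}$ be the Newton tensor. The derivative of $(f^\mu)^k$ converges to that of $\sigma_k$ as $\mu\to0$. Hence there is $\mu=\mu_j>0$ such that on $\overline{B_1}$, for all $t$,
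\begin{gather}
\kappa[U]\in\Gamma_k,\qquad \sigma_k^{1/k}(\kappa[U])\geq e^{-1/j}\Psi,\label{mu1}\\
|T^{il}\nabla_{il}\hat\rho-k\Psi^{k-1}\Delta_F\hat\rho|+|\tr T-k\Psi^{k-1}\F|\leq1/j.\label{mu2}
\end{gather}
We denote the corresponding solutions by $U_{j,t}$.

\subsection{Convergence}

\begin{lemma}\label{conv}
If $\varepsilon$ is sufficiently small, then $u\leq U_{j,0}\leq u+C/j$ on $\overline{B_1}$.
\end{lemma}

\begin{proof}
For $a\geq0$ we have $\kappa[V]=\theta\kappa[V+a]+(1-\theta)\tau\omega\one$ with $\theta=\phi(V)/\phi(V+a)$. So if $V+a$ is admissible at a point, then so is $V$, and by \eqref{norm},
\begin{equation}\label{shift}
\frac{\sigma_k^{1/k}(\kappa[V])}{\psi(x,V)}\geq e^{-3\varepsilon a}\,\frac{\sigma_k^{1/k}(\kappa[V+a])}{\psi(x,V+a)}.
\end{equation}
Assume $8C_0\varepsilon\leq1$. The maxima below are bounded in terms of $N_0$, so the values of $t$ that we use lie in $[-1,1]$ for small $\varepsilon$.

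Let $a(t)=\max_{\overline{B_3}}(\underline u-U_{j,t})\geq0$, a nondecreasing function. If $a(t)>0$, then $U_{j,t}+a(t)$ touches $u$ from above at an interior point, because $U_{j,t}\geq u_0$. The penalty term vanishes there, so \eqref{shift} gives $t\geq-3\varepsilon a(t)$. Suppose $a(0)>0$, and take $t=-4\varepsilon a(0)$. Then $a(t)=0$, whence $a(0)\leq C_0|t|\leq a(0)/2$. Thus $a(0)=0$.

Let $a'(t)=\max_{\overline{B_1}}(U_{j,t}-u)$, a nonincreasing function. If $a'(t)>2/j$, then $U_{j,t}-a'(t)$ touches $u$ from below at an interior point. By \eqref{mu1} and \eqref{shift}, $t\leq1/j+3\varepsilon a'(t)$. For $t=2/j+3\varepsilon a'(0)$ we therefore have $a'(t)\leq2/j$. Hence $a'(0)\leq2/j+C_0t$, which implies $a'(0)\leq C/j$.
\end{proof}

From now on $\varepsilon$ is fixed, and constants may depend on $\psi$ but not on $j$ or $t$. We have $|U_{j,t}-u|\leq C(1/j+|t|)$ on $\overline{B_1}$. Choose $t_0\in(0,1)$ and $j_0$ so that $U_{j,t}<\overline u$ on $\overline{B_{3/4}}$ for $j\geq j_0$ and $-t_0\leq t\leq0$. We call these functions \emph{approximating solutions}. In $B_{3/4}$ they are admissible and satisfy \eqref{eqU} with $\Psi=e^t\psi$. After restricting $j$ to a subsequence, $U_{j,-t_0}$ converges uniformly on $\overline{B_1}$ to a Lipschitz function $u^*\geq u$.

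\subsection{Comparison principle and the contact set}

Let $\rho=\phi\hat\rho=-\omega\,\partial_tU>0$. By \eqref{JL} and \eqref{Jrho}, every approximating solution satisfies
\begin{equation}\label{Lrho}
L\rho\leq C\rho-c\quad\mbox{in }B_{3/4}.
\end{equation}
Differential inequalities for continuous functions are meant in the viscosity sense.

\begin{lemma}\label{comp}
There is $C_1$ with the following property. Let $\chi$ be continuous on a closed ball $\overline B\subset B_{3/4}$, with $\chi\leq M$ and $L\chi\geq-M$ in $B$ for some $M>0$. If $M'\geq C_1M$ and $\chi\leq M'\rho$ on $\partial B$, then $\chi\leq M'\rho$ in $B$.
\end{lemma}

\begin{proof}
At a positive maximum of $\chi-M'\rho$ we have $M'\rho<M$. So \eqref{Lrho} gives $-M\leq M'L\rho\leq CM-cM'$, which is false for large $C_1$.
\end{proof}

\begin{prop}\label{contact}
In $B_{3/4}$ we have $S=\{u^*=u\}$. Moreover, for each compact set $E\subset B_{3/4}\setminus S$ there are $c_E,t_1>0$ such that $\rho\geq c_E$ on $E$ for all large $j$ and $-t_1\leq t\leq0$.
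\end{prop}

\begin{proof}
Let $E\subset B_{3/4}$ be compact, with $u^*-u\geq4\delta>0$ on a neighborhood $E'$ of $E$. Put $V=U_{j,-t_0}-\delta$. For large $j$ and $t\leq0$ near zero, we have $V<\overline u$ in $B_1$, $V\leq u\leq U_{j,t}$ on $\partial B_1$, and $V-U_{j,t}\geq\delta$ on $E'$. The penalty term vanishes on $\{V>U_{j,t}\}$. So Proposition \ref{pog} bounds the curvature of $U_{j,t}$ on $E'$ uniformly. By the Evans--Krylov and Schauder estimates, $u$ is smooth near $E$. The coefficients of $L$ are bounded on $E'$. Lemma \ref{comp} with $\chi=r^2-|x-x_1|^2$, where $x_1\in E$ and $r$ is small, gives the lower bound for $\rho$.

Conversely, suppose that $u^*(x_0)=u(x_0)$ and that $u$ is smooth near $x_0$. Then $U_{j,-t_0}-u+|x-x_0|^4$ has local minima $a_j\to0$ at points $x_j\to x_0$. At $x_j$,
\[ e^{-t_0}\psi(x_j,U_{j,-t_0})=f^{\mu_j}(\kappa[U_{j,-t_0}])\geq\sigma_k^{1/k}\big(\kappa[u-|x-x_0|^4+a_j]\big). \]
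In the limit $e^{-t_0}\geq1$, a contradiction.
\end{proof}

Since $-\partial_tU\geq\rho$, integration in $t$ gives our test for regularity:
\begin{equation}\label{test}
\rho(0)\geq c>0\mbox{ for all large $j$ and all }t\in[-t_1,0]\quad\Longrightarrow\quad0\notin S.
\end{equation}
Here $c$ and $t_1$ are any positive numbers independent of $j$.

\section{Estimates for the singular set}

\subsection{Upper bound}

We use the logarithmic test function which derives stability from a positive supersolution, as in \cite{FCS}.

\begin{proof}[Proof of Theorem \ref{T2}(a)]
We work on the graph of an approximating solution over $B_{3/4}$. The Newton tensors $T_{l-1}=\partial\sigma_l/\partial h$, $1\leq l\leq k$, are positive definite and divergence free \cite{Re}. Their traces are $(n-l+1)\sigma_{l-1}$. With $Y=\partial_z$,
\[ \operatorname{div}(T_{l-1}Y^\top)=l\,\frac\omega\phi\,\sigma_l-b(n-l+1)\sigma_{l-1}. \]
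Integrate against cutoff functions. By induction on $l$, the integrals of $\sigma_l$ over compact subsets of $B_{3/4}$ are bounded independently of $j$ and $t$.

By \eqref{Jrho}, \eqref{mu2} and $\N\geq0$, for large $j$,
\[ \operatorname{div}(T\nabla\hat\rho)\leq-c+C(1+\sigma_{k-1})\hat\rho. \]
Multiply by $\eta^2/\hat\rho$, where $\eta\in C_c^\infty(B_{3/4})$ equals $1$ on $B_{1/2}$, and integrate by parts. Since $T(\nabla\hat\rho,\nabla(\eta^2/\hat\rho))\leq T(\nabla\eta,\nabla\eta)$, we get
\[ c\int\frac{\eta^2}{\hat\rho}\leq\int T(\nabla\eta,\nabla\eta)+C\int\eta^2(1+\sigma_{k-1})\leq C. \]
The Cauchy--Schwarz inequality in $t$ gives
\[ \int_{B_{1/2}}\frac{dx}{U_{j,-t_0}-U_{j,0}}\leq\frac1{t_0^2}\int_{-t_0}^0\int_{B_{1/2}}\frac{dx\,dt}{-\partial_tU_{j,t}}\leq C. \]
By Fatou's lemma, $1/(u^*-u)\in L^1(B_{1/2})$. The function $u^*-u$ is Lipschitz and vanishes on $S\cap B_{3/4}$. Hence the $r$-neighborhood of $S\cap B_{1/4}$ has measure at most
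\[ Cr\int_{B_{1/2}\cap\{u^*-u\leq Cr\}}\frac{dx}{u^*-u}=o(r). \]
So $S\cap B_{1/4}$ can be covered by $o(r^{1-n})$ balls of radius $r$, and it is $\Hm^{n-1}$-null.

In $\Gamma_2$ we have $|\kappa|\leq\sigma_1=\phi\operatorname{div}_{\R^n}(\omega DU)+n\tau\omega$. Therefore $\int_{B_r(x)}|D^2U_{j,0}|\leq Cr^{n-1}$ for balls in $B_{1/2}$. In the limit, $D^2u$ is a measure with the same bound, so it gives no mass to $\Hm^{n-1}$-null sets. It is smooth off $S$, hence absolutely continuous.
\end{proof}

\subsection{Lower bound}

Let $\mathcal A$ be the compact set of nonnegative symmetric matrices of trace one which have at least $m$ eigenvalues not less than $c_1=c_0/(1+N^2)$. It depends only on $n,k,N_0$. By \eqref{LT},
\begin{equation}\label{inA}
\Big(\sum f_i|\xi_i|^2\Big)^{-1}\sum f_i\,\xi_i\otimes\xi_i\in\mathcal A.
\end{equation}
The singular set obeys a maximum principle similar to the one White \cite{Wh} uses for minimal varieties.

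\begin{lemma}\label{maxS}
If $\chi\in C^2$ and $\chi|_S$ has a local maximum at $x_*\in S$, then $\tr(aD^2\chi(x_*))\leq0$ for some $a\in\mathcal A$.
\end{lemma}

\begin{proof}
Normalize at $x_*=0$ as in Section 4, and suppose the assertion is false. Subtract $|x|^4$ from $\chi$ and add a suitable constant. Then for some small $R$,
\[ \chi(0)>0,\qquad\chi<0\mbox{ on }S\cap\partial B_R,\qquad\tr(aD^2\chi)\geq0\mbox{ in $B_R$ for all }a\in\mathcal A. \]
By \eqref{inA}, $L\chi\geq-C$. The compact set $E=\partial B_R\cap\{\chi\geq0\}$ misses $S$. Proposition \ref{contact} and Lemma \ref{comp} give $\chi\leq M'\rho$ in $B_R$ for a fixed $M'$, all large $j$ and all $t\leq0$ near zero. By \eqref{test}, $0\notin S$, a contradiction.
\end{proof}

Let $\Hm^m_\infty(E)$ be the infimum of $\sum r_i^m$ over countable covers of $E$ by balls of radii $r_i$. The next lemma is an $m$-dimensional form of the Alexandrov--Bakelman--Pucci argument. Compare Santilli \cite{San} for sets of bounded mean curvature, and Mooney \cite{Mo2} for the use of contact sets in proving a $W^{2,p}$ criterion.

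\begin{lemma}\label{ABP}
Let $\Theta$ be continuous on a compact set $D\subset\R^n$. Let $E\subset D$, $M\geq0$, and let $B$ be a ball of radius $R$. Suppose that for every $x\in B$, each maximum point $y$ of $\Theta(y)-|y-x|^2/2$ on $D$ lies in $E$ and has the following property: if $\chi$ is a quadratic polynomial with $D\chi(y)=x-y$, and $(\Theta+\chi)|_D$ has a local maximum at $y$, then $\tr(aD^2\chi)\leq M$ for some $a\in\mathcal A$. Then $\Hm^m_\infty(E)\geq c(n,c_1,M)R^m$.
\end{lemma}

\begin{proof}
The function $\varphi(x)=\max_{y\in D}\big(\Theta(y)+x\cdot y-|y|^2/2\big)$ is convex. Let $x_0\in B$ be a point where it is twice differentiable, with Hessian $P\geq0$. The maximum is then attained at $y_0=D\varphi(x_0)\in E$. Let $P_\delta=P+\delta I$ with $\delta>0$. For $y\in D$ and small $e\in\R^n$,
\[ \Theta(y)+(x_0+e)\cdot y-\tfrac12|y|^2\leq\varphi(x_0)+y_0\cdot e+\tfrac12P_\delta e\cdot e. \]
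Take $e=P_\delta^{-1}(y-y_0)$. We see that $\Theta+\chi$ has a local maximum at $y_0$, where
\[ \chi(y)=x_0\cdot y-\tfrac12|y|^2+\tfrac12P_\delta^{-1}(y-y_0)\cdot(y-y_0). \]
Thus $\tr(aP_\delta^{-1})\leq M+1$ for some $a\in\mathcal A$. It follows that the quadratic form $P_\delta^{-1}$ is at most $(M+1)/c_1$ on the unit sphere of an $m$-dimensional subspace. Letting $\delta\to0$, we find that $P$ has $m$ eigenvalues not less than $c_1/(M+1)$. Hence some principal $m\times m$ minor of $P$ is at least $c$.

By Alexandrov's theorem this holds at almost every $x_0\in B$. By Fubini's theorem there are a translate of a coordinate $m$-plane and a Borel subset $G$ of it, of measure at least $cR^m$, which consists of such points and on which the restriction $\varphi_0$ of $\varphi$ has $\det D^2\varphi_0\geq c$. The Monge--Amp\`ere measure of $\varphi_0$ dominates $\det D^2\varphi_0\,dx$, so $|D\varphi_0(G)|\geq cR^m$. But $D\varphi_0(G)$ lies in the orthogonal projection of $E$ to the coordinate plane.
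\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(b), (c) and Theorem \ref{T1}(iii)]
Apply Lemma \ref{ABP} with
\[ \Theta=0,\quad D=S\cap\overline{B_r(x)},\quad E=S\cap B_r(x),\quad B=B_{r/2}(x),\quad M=0. \]
A point of $D$ nearest to a point of $B$ lies in $E$, and Lemma \ref{maxS} supplies the remaining hypothesis. This proves (b), and hence Theorem \ref{T1}(iii). For (c), maximize $|x|^2$ over the compact subset and use Lemma \ref{maxS}.
\end{proof}

\section{Two-point curvature estimate}

Let $U$ be an approximating solution. Put
\[ E(x,y)=U(y)-U(x)-DU(x)\cdot(y-x),\qquad\Pi(x,y)=|y-x|^2+r^2. \]
For $A_0\leq A\leq1/r$ define the continuous function
\[ \K(x)=\max_{|y-x|\leq1/8}\frac{2E(x,y)+Ar^2}{\Pi(x,y)},\qquad x\in\overline{B_{1/4}}. \]
Taking $y=x$ shows $\K\geq A$. Also $2E+Ar^2\leq C\sqrt\Pi$. So at a maximizing point $y$,
\begin{equation}\label{K0}
\K\sqrt\Pi\leq C,\qquad|E|\leq\K\Pi.
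\end{equation}
We fix $A_0\geq1$ so large that the first inequality forces $\sqrt\Pi<1/8$.

\begin{prop}\label{twopoint}
There are $Q\geq1$ and $c,C,C_2>0$, independent of $U$, $r$ and $A$, such that $G=\K^Q$ satisfies
\[ LG\geq G\Big[\frac{(c\,\K^{1-k}\F-C)^+}{\K\Pi}-C_2\sum f_i(1+\lambda_i^2)\Big]\quad\mbox{in }B_{1/4}, \]
where $\Pi$ is evaluated at any maximizing point.
\end{prop}

\begin{proof}
Let $\gamma\in C^2$ touch $\K$ from above at $x_0$, and let $y_0$ be a maximizing point. Then $E+\frac12Ar^2-\frac12\gamma(x)\Pi$ has a local maximum at $(x_0,y_0)$. Put $d=y_0-x_0$ and $q=DU(y_0)-DU(x_0)$. Varying $y$ alone, and then $x$ and $y$ together, gives
\begin{equation}\label{K1}
q=\gamma d,\qquad D^2U(y_0)\leq\gamma I,\qquad q_i-\lambda_id^i=\tfrac12\Pi\gamma_i.
\end{equation}
Take $\hat\xi_i=\xi_i+\delta_i$ from Lemma \ref{frames}. The second derivative in the direction $(\xi_i,\hat\xi_i)$ gives
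\begin{equation}\label{K2}
\begin{aligned}
\tfrac12\Pi D^2\gamma(\xi_i,\xi_i)\geq{}&D^2U(y_0)(\hat\xi_i,\hat\xi_i)-\lambda_i-D^3U(\xi_i,\xi_i,d)\\
&-2\lambda_i\tilde g(\delta_i,\xi_i)-2\gamma_i\,d\cdot\delta_i-\gamma|\delta_i|^2.
\end{aligned}
\end{equation}
We multiply by $f_i=f_i(\kappa[U](x_0))$, sum over $i$, and insert \eqref{eqlam} and \eqref{diff}.

Let $X$, $\hat X$ be the points of the graph over $x_0$, $y_0$, and let a hat on $w$ or $b$ denote the value at $y_0$. The matrix $M_{il}=D^2U(y_0)(\hat\xi_i,\hat\xi_l)+\hat b\,\delta_{il}$ has $F(M)=\hat w\tilde\Psi(\hat X)$. By \eqref{conc},
\[ \mathcal D:=\sum f_iM_{ii}-F(M)\geq0. \]
The terms which contain $b$ are
\[ -\big(\hat b-b-b'(U)\,DU\cdot d\big)\F\geq-C(|E|+|d|^2)\F\geq-C\gamma\Pi\F. \]
By convexity, $\hat w-w\geq\omega DU\cdot q$. So the terms which contain $\tilde\Psi$ are
\[ \begin{aligned}
&\hat w\tilde\Psi(\hat X)-w\tilde\Psi(X)-wD\tilde\Psi\cdot(d,DU\cdot d)-\omega\tilde\Psi D^2U(DU,d)\\
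&\qquad\geq\omega\tilde\Psi\,DU\cdot(q-D^2U\,d)-C(|q||d|+|E|+|d|^2)\\
&\qquad\geq\tfrac12\Pi\,\omega\tilde\Psi\,DU\cdot D\gamma-C\gamma\Pi.
\end{aligned} \]
The remaining term of \eqref{diff} is too large to be estimated alone. It combines with the change of frame: by Lemma \ref{frames} and \eqref{K1},
\[ -2\lambda_i^2U_id^i-2\lambda_i\tilde g(\delta_i,\xi_i)\geq\Pi\lambda_iU_i\gamma_i-C|\lambda_i|\pi_i^2. \]
Altogether \eqref{K2} yields
\begin{equation}\label{K3}
\tfrac12\Pi L\gamma\geq\mathcal D-C\gamma\Pi\F-C\sum f_i\big(\Pi|\lambda_i\gamma_i|+|\lambda_i|\pi_i^2+|\gamma_i||d|\pi_i+\gamma\pi_i^2\big).
\end{equation}

Let $\mathcal E=\sum f_i(\lambda_i^2+\gamma_i^2/\gamma^2)$. From \eqref{K1} and $\gamma^2\Pi\leq C$ we have $q_i^2\leq C\Pi(\lambda_i^2+\gamma_i^2/\gamma^2)$. Hence
\[ \sum f_i\pi_i^2\leq C\Pi\mathcal E,\qquad\pi_i\leq C|q|\leq C\gamma\sqrt\Pi. \]
By the Cauchy--Schwarz inequality, each of the last four sums in \eqref{K3} is at most $C\gamma\Pi\mathcal E$. Thus
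\begin{equation}\label{K4}
\frac{L\gamma}\gamma\geq\frac{2\mathcal D}{\gamma\Pi}-C_3\sum f_i\Big(1+\lambda_i^2+\frac{\gamma_i^2}{\gamma^2}\Big).
\end{equation}
Passing to $\gamma^Q$ with $Q=C_3+1$ removes the gradient term.

It remains to bound $\mathcal D$ from below. By \eqref{K1} and $\tr M>0$ we have $|M|\leq C\gamma$. The function $F^k$ is a polynomial of degree $k$ with bounded coefficients, and $F(M)\geq c$. So $F^k(M-sI)>0$ for $0\leq s\leq c\gamma^{1-k}$, and the eigenvalues of $M-c\gamma^{1-k}I$ lie in $\Gamma^\mu$. Then \eqref{conc} gives $\sum f_iM_{ii}\geq c\gamma^{1-k}\F$. Therefore $\mathcal D\geq(c\gamma^{1-k}\F-C)^+$.
\end{proof}

The term $\sum f_i\lambda_i^2$ can be absorbed by adding a multiple of the function $W$ from \eqref{W}. As a first consequence, a large value of $\K$ spreads to a set of dimension $m$.

\begin{lemma}\label{spread}
For every $M\geq1$ there are $\delta(M),c(M)>0$, independent of $U$, $r$ and $A$, with the following property. If $\K\leq M\K(x_1)$ and $W\leq W(x_1)+\delta(M)$ in $B_R(x_1)\subset B_{1/4}$, then
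\[ \Hm^m_\infty\big(\{\K>\K(x_1)/2\}\big)\geq c(M)R^m. \]
\end{lemma}

\begin{proof}
Put $M_1=4M^Q$, $\delta(M)=1/(C_2M_1)$ and
\[ \Theta_0=4\big(\K/\K(x_1)\big)^Q-3+C_2M_1\big(W-W(x_1)\big). \]
By Proposition \ref{twopoint} and \eqref{W}, $L\Theta_0\geq-C(M)\F$ in $B_R(x_1)$. Also $\Theta_0(x_1)=1$, $\Theta_0\leq M_1$, and $\K>\K(x_1)/2$ wherever $\Theta_0>0$.

Apply Lemma \ref{ABP} to $\Theta=R^2\Theta_0/(16M_1)$ on $D=\overline{B_R(x_1)}$, taking for $B$ the concentric ball of radius $R/(4\sqrt{M_1})$. For $x\in B$, the maximum of $\Theta(y)-|y-x|^2/2$ is positive, as one sees at $y=x_1$. So a maximum point has $\Theta_0(y)>0$ and $|y-x|^2<R^2/8$, and it is interior to $D$. For $\chi$ as in that lemma we get $L\chi(y)\leq C(M)\F$. Since $|D\chi(y)|\leq1$ and $\F\geq1$, the matrix $a$ in \eqref{inA} satisfies $\tr(aD^2\chi)\leq C(M)$.
\end{proof}

\section{Interior regularity}

We keep the normalization of Section 4 at an arbitrary point of $\Omega$. Say that an approximating solution is \emph{$s$-close} if $\sup_{B_1}|U-u|\leq s^2$. For fixed $s$ this holds whenever $j$ is large and $|t|$ is small. If $U$ is $s$-close, $x\in\overline{B_{1/4}}$, $s\leq1/8$ and $\ell$ is affine with $|D\ell|\leq N$, then Lemma \ref{grad} gives
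\begin{equation}\label{close}
\sup_{B_s(x)}|DU-D\ell|+\frac1s\sup_{|y-x|\leq s}|E(x,y)|\leq Cs+Cs^{-n-1}\int_{B_{2s}(x)}|u-\ell|.
\end{equation}

\subsection{The H\"older criterion}

\begin{prop}\label{flat}
Suppose that there is $R\in(0,1/4)$ with the following property. For every $\theta\in(0,1)$ there is $s_\theta>0$ such that
\begin{equation}\label{star}
E(x,y)\leq\theta s^{2-2/k}\quad\mbox{if }x\in B_R,\ |y-x|\leq s\leq s_\theta\mbox{ and $U$ is $s$-close}.
\end{equation}
Then $0\notin S$.
\end{prop}

\begin{proof}
Let $\theta$ be small, to be chosen. Put $A=\theta r^{-2/k}$, and let $U$ be $r$-close. We take $r$ so small that $A\geq A_0$ and, by \eqref{K0}, $\sqrt\Pi\leq s_\theta$ at maximizing points. Then \eqref{star} with $s=\sqrt\Pi$ gives $\K\Pi=2E+Ar^2\leq3\theta\Pi^{1-1/k}$. Hence
\[ \K^k\Pi\leq(3\theta)^k,\qquad A\leq\K\leq3A\quad\mbox{in }B_R. \]
By Proposition \ref{twopoint} and \eqref{W}, the function $\Theta=(\K/A)^Q+3^QC_2W$ satisfies
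\[ 0\leq\Theta\leq C_4,\qquad L\Theta\geq(c\,\theta^{-k}-C)\F-Cr^{-2}, \]
with constants independent of $\theta$, $r$ and $U$. Put $\chi=\Theta+1-(C_4+1)|x|^2/R^2$. Then $\chi(0)\geq1$, and $\chi\leq0$ on $\partial B_R$. Fix $\theta$ small in terms of $R$ and the constants above, and then fix $r$. We obtain $L\chi\geq-Cr^{-2}$. By Lemma \ref{comp}, $\rho(0)\geq cr^2$ for every $r$-close $U$. Now \eqref{test} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}(ii)]
Take for $\ell$ in \eqref{close} the tangent function of $u$ at $x$. This gives $E\leq Cs^2+o(s^{2-2/k})$, which is \eqref{star}.
\end{proof}

\subsection{The Sobolev criterion}

\begin{proof}[Proof of Theorem \ref{T1}(i)]
Let $p=k(k-1)/2$ and $H=1+|D^2u|\in L^p(B_1)$. We verify \eqref{star} in three steps.

\emph{Step 1. The superlevel sets of $\K$ are small.} We claim that if $U$ is $r$-close and $T\geq2A$, then
\begin{equation}\label{level}
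\Hm^m_\infty(\{\K>T\})\leq C\,(Tr^{2/k})^{-p}I(T),\qquad I(T)=\int_{B_1\cap\{H>cT\}}H^p.
\end{equation}
Note that $I(T)$ decreases to $0$ as $T\to\infty$.

Let $\K(x)>T$, let $y$ be a maximizing point, and put $s=\max\{r,|y-x|\}$. Choose $\ell$ so that $u-\ell$ and its gradient have mean zero on $B_{2s}(x)$. By \eqref{close} and the Poincar\'e inequality,
\[ T<\K(x)\leq A+Cs^{-n}\int_{B_{2s}(x)}H. \]
For small $c$ the set $\{H\leq cT\}$ contributes at most $T/4$ to the last term. H\"older's inequality and $n-m=k-1=2p/k$ then give
\[ \int_{B_{2s}(x)\cap\{H>cT\}}H^p\geq cT^ps^n\geq c\,(Tr^{2/k})^ps^m. \]
The Vitali covering lemma proves \eqref{level}.

\emph{Step 2. The solution $u$ is differentiable at $0$.} Write $U_j=U_{j,0}$ and $W_j=e^{|DU_j|^2}$. Let $W^*$ be the upper limit of $W_j(x)$ as $j\to\infty$ and $x\to0$. Along a subsequence choose $x_j\to0$ such that $W_j(x_j)\to W^*$ and $DU_j(x_j)$ converges to some $q_0$. We claim that
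\begin{equation}\label{oneside}
u(y)\leq q_0\cdot y+o(|y|).
\end{equation}
Otherwise there are $\theta\in(0,1)$ and arbitrarily small $y\neq0$ with $u(y)-q_0\cdot y\geq\theta|y|$. Take $r=|y|$ and $A=A_0$. For large $j$ in the subsequence, $U_j$ is $r$-close and $\K(x_j)\geq\theta/(2r)$. By \eqref{K0}, $\K\leq M\K(x_j)$ with $M=C/\theta$. By the definition of $W^*$ there is $R>0$, independent of $r$, such that $W_j\leq W_j(x_j)+\delta(M)$ in $B_R(x_j)$ for large $j$. Lemma \ref{spread} and \eqref{level} with $T=\theta/(4r)$ give
\[ c(M)R^m\leq C\theta^{-p}I\big(\theta/(4r)\big). \]
This is false for small $r$, and \eqref{oneside} follows.

By \eqref{oneside}, every locally uniform limit $v$ of $u(rx)/r-q_0\cdot x$ as $r\to0$ satisfies $v\leq0=v(0)$. Since $\sigma_1(\kappa[U_j])>0$, we have $\tilde g^{il}D_{il}U_j\geq-C$. So $v$ is a viscosity subsolution of $\mathcal M^+(D^2v)=0$, where $\mathcal M^+$ is the Pucci operator with constants $(1+N^2)^{-1}$ and $1$. The strong maximum principle \cite[Chapter 4]{CC} gives $v\equiv0$. Thus $u$ is differentiable at $0$.

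\emph{Step 3. Proof of \eqref{star}.} Let $M=2^{m/p}$. By Step 2 and \eqref{close} with $\ell=q_0\cdot x$, there is $R_0\in(0,1/8)$ such that the oscillation of $W$ on $B_{R_0}$ is at most $\delta(M)$ for every $R_0$-close $U$. Given $\theta\in(0,1)$, let $r\leq R_0$ be small, put $A=\theta r^{-2/k}$, and let $U$ be $r$-close. Let $x_1$ be a maximum point of
\[ (1-|x|/R_0)^{m/p}\,\K(x)\quad\mbox{on }\overline{B_{R_0}}, \]
and suppose that the maximum is at least $4A$. With $R=(R_0-|x_1|)/2$ we have $\K\leq M\K(x_1)$ in $B_R(x_1)$. Moreover $T=\K(x_1)/2$ satisfies $T\geq2A$ and $R^mT^p\geq cR_0^mA^p$. Lemma \ref{spread} and \eqref{level} give
\[ cR_0^m\theta^p\leq I(\theta r^{-2/k}). \]
This fails for all $r\leq s_\theta$ if $s_\theta$ is small. For such $r$ we conclude that $\K\leq4MA$ in $B_{R_0/2}$. Hence $E(x,y)\leq4M\theta r^{2-2/k}$ for $x\in B_{R_0/2}$ and $|y-x|\leq r$. As $\theta$ is arbitrary, this is \eqref{star}, and Proposition \ref{flat} completes the proof.
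\end{proof}

\subsection{A priori estimate}

\begin{proof}[Proof of Corollary \ref{C1}]
Suppose that solutions $u_l$ satisfy the hypotheses and that $|\kappa[u_l]|(x_l)\to\infty$, where $x_l\to x_0\in\overline{B_{1/2}}$. A subsequence converges uniformly to a Lipschitz viscosity solution $u$. If $k\geq3$, then $u$ inherits condition (i) or (ii) of Theorem \ref{T1}; for (i), recall that $|\kappa|\leq\sigma_1$. If $k=2$, Theorem \ref{T2} applies. In each case $u$ is smooth and admissible. Normalize at $x_0=0$. For small $\delta>0$ the function $V=u+\delta(\frac12-|x|^2)$ is admissible on $\overline{B_1}$. For large $l$ we have $V\leq u_l$ on $\partial B_1$ and $V-u_l\geq\delta/8$ on $B_{1/2}$. Proposition \ref{pog} with $\mu=0$ now bounds $|\kappa[u_l]|(x_l)$, a contradiction.
\end{proof}

\section{Singular solutions}

We prove Theorem \ref{T3} in the coordinates of the introduction. Write $x=(x',x'')\in\R^k\times\R^{n-k}$. Let $\iota=1$ in $\mathbb{H}^{n+1}$ and $\iota=0$ in $\R^{n+1}$. On a ball contained in $B_{1/2}\subset\R^k$, and for a constant $c>0$, consider
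\begin{equation}\label{MA}
\det D^2\varphi=c\,P^{(k+2)/2},\qquad P=1+|D\varphi|^2+2\iota(\varphi-x'\cdot D\varphi).
\end{equation}
Note that $P>0$ when $\varphi\geq0$.

\begin{lemma}\label{cyl}
Let $\varphi\geq0$ be a convex viscosity solution of \eqref{MA}. In $\R^{n+1}$, the function $u=\varphi(x')$ is a viscosity solution of \eqref{main} with $\psi^k=c$. In $\mathbb{H}^{n+1}$, the function $u=(1+2\varphi(x')-|x|^2)^{1/2}$, $|x|<1$, is a viscosity solution with $\psi^k=c\,z^k(z^2+|x''|^2)$.
\end{lemma}

\begin{proof}
In both cases $\kappa[u]$ consists of the eigenvalues of $w^{-1}\tilde g^{-1}D^2\varphi$, where $\varphi$ is regarded as a function of $x$. This is true for every $C^2$ function $\varphi(x)$, and test functions for $u$ correspond to test functions for $\varphi$. If $\varphi$ depends only on $x'$, then
\[ \sigma_k(\kappa[u])=w^{-k-2}(1+|D_{x''}u|^2)\det D^2_{x'}\varphi. \]
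In $\R^{n+1}$ we have $w^2=P$. In $\mathbb{H}^{n+1}$ we have $w^2=P/u^2$ and $D_{x''}u=-x''/u$. This gives the stated $\psi$.

Let a test function with Hessian $M$ touch $\varphi(x')$ from above. Add $\delta I$ to the Hessian of its second order Taylor polynomial and minimize over $x''$. We obtain a test polynomial in $x'$ whose Hessian $M'$ satisfies $M+\delta I\geq\operatorname{diag}(M',0)$. Ellipticity and $\delta\to0$ give the subsolution property. For an admissible test function from below, maximize over $x''$ to get $M-\delta I\leq\operatorname{diag}(M',0)$. For small $\delta$, admissibility forces $k$ positive eigenvalues. So $M'>0$, and the supersolution property follows in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
(a) Let $r=|(x_1,\ldots,x_{k-1})|$, $s=r^{2/k}$, $t=x_k$ and $\gamma=2-2/k>1$. We seek $\varphi=r^\gamma h(s,t)$. With $\mathcal T=\gamma+\frac2ks\partial_s$, equation \eqref{MA} with $c=1$ becomes
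\begin{gather*}
(\mathcal Th)^{k-2}\big[h_{tt}\,(\mathcal T-1)\mathcal Th-(\mathcal Th_t)^2\big]=P^{(k+2)/2},\\
P=1+s^{k-2}(\mathcal Th)^2+s^{2k-2}h_t^2+2\iota s^{k-1}(h-\mathcal Th-th_t).
\end{gather*}
Prescribe $h=1$ and $h_t=0$ on $t=0$. There the coefficient of $h_{tt}$ is $\gamma^{k-1}(\gamma-1)>0$. The Cauchy--Kowalevski theorem gives an analytic solution near $(0,0)$.

Near the origin, $D^2\varphi>0$ for $r>0$, $|D\varphi|\leq Cr^{1-2/k}$ and $|D^2\varphi|\leq Cr^{-2/k}$. So $\varphi$ is convex and lies in $C^{1,1-2/k}$, and it lies in $W^{2,p}$ whenever $2p/k<k-1$. On the axis $r=0$ no $C^2$ function touches $\varphi$ from above, and none with positive definite Hessian touches it from below. Hence $\varphi$ is a viscosity solution, singular exactly on the axis. Lemma \ref{cyl} gives $u_1$.

(b) Mooney \cite{Mo} constructed convex solutions of $\det D^2\varphi_0=1$ in $\R^k$, defined on a bounded domain, which fail to be strictly convex on a set $S_0$ of dimension greater than $k-1-\delta$. Restrict to a small ball $B$, translate, and add a constant. We may then assume that $B\subset B_{1/2}$ is centered at $0$, that $\varphi_0$ is Lipschitz and nonnegative on $\overline B$, and that $\dim(S_0\cap B)>k-1-\delta$. For small $c$, $\varphi_0$ is a subsolution of \eqref{MA}. Perron's method gives a convex viscosity solution $\varphi\geq\varphi_0$ with the same boundary values.

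By Caffarelli's theorem \cite{Ca}, each point of $S_0\cap B$ lies in a compact convex subset of $\overline B$ on which $\varphi_0$ is affine and whose extreme points are on $\partial B$. By convexity $\varphi\leq\varphi_0$ on this set, so the two functions agree there. Thus $\varphi$ is affine on a segment containing the point, and by \eqref{MA} it is not $C^2$ nearby. Lemma \ref{cyl} gives a solution which is singular on $(S_0\cap B)\times\R^{n-k}$ within its domain. Its restriction to a suitable ball is $u_2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. 16 (2012).

\bibitem{ALM} B. Andrews, M. Langford and J. McCoy, \emph{Non-collapsing in fully non-linear curvature flows}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013).

\bibitem{Ca} L. Caffarelli, \emph{A localization property of viscosity solutions to the Monge--Amp\`ere equation and their strict convexity}, Ann. of Math. 131 (1990).

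\bibitem{CC} L. Caffarelli and X. Cabr\'e, \emph{Fully Nonlinear Elliptic Equations}, Amer. Math. Soc., 1995.

\bibitem{CW} K.-S. Chou and X.-J. Wang, \emph{A variational theory of the Hessian equation}, Comm. Pure Appl. Math. 54 (2001).

\bibitem{CM} T. Collins and C. Mooney, \emph{Dimension of the minimum set for the real and complex Monge--Amp\`ere equations in critical Sobolev spaces}, Anal. PDE 10 (2017).

\bibitem{FS} Z. Fan and R. Shankar, \emph{Interior estimates and regularity for the scalar curvature equation in dimension 4}, arXiv:2608.22748.

\bibitem{FCS} D. Fischer-Colbrie and R. Schoen, \emph{The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature}, Comm. Pure Appl. Math. 33 (1980).

\bibitem{GS} B. Guan and J. Spruck, \emph{Hypersurfaces of constant curvature in hyperbolic space II}, J. Eur. Math. Soc. 12 (2010).

\bibitem{GQ} P. Guan and G. Qiu, \emph{Interior $C^2$ regularity of convex solutions to prescribing scalar curvature equations}, Duke Math. J. 168 (2019).

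\bibitem{Hu} X. Hu, \emph{Sharp Hausdorff bounds for the interior singular set of convex $k$-Hessian solutions}, arXiv:2607.28988.

\bibitem{JJ} H. Jiao and Y. Jiao, \emph{The Pogorelov estimates for degenerate curvature equations}, arXiv:2207.00863.

\bibitem{JLZ} X. Jin, J. Liu and X. Zhang, \emph{Interior regularity of real and complex $k$-Hessian equations}, arXiv:2612.06142.

\bibitem{Ko} N. Korevaar, \emph{A priori interior gradient bounds for solutions to elliptic Weingarten equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 4 (1987).

\bibitem{Kr} N. V. Krylov, \emph{Boundedly inhomogeneous elliptic and parabolic equations in a domain}, Izv. Akad. Nauk SSSR Ser. Mat. 47 (1983).

\bibitem{LW} Z. Li and K. Wu, \emph{Interior Hessian estimates for the quadratic Hessian equation}, arXiv:2608.23233.

\bibitem{LT} M. Lin and N. S. Trudinger, \emph{On some inequalities for elementary symmetric functions}, Bull. Austral. Math. Soc. 50 (1994).

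\bibitem{MY} X. Mei and J. Yan, \emph{The asymptotic Plateau problem for hypersurfaces of constant $H_k$ curvature in hyperbolic space}, arXiv:2609.01104.

\bibitem{Mo} C. Mooney, \emph{Partial regularity for singular solutions to the Monge--Amp\`ere equation}, Comm. Pure Appl. Math. 68 (2015).

\bibitem{Mo2} C. Mooney, \emph{Remarks on the quadratic Hessian equation}, arXiv:2505.14586.

\bibitem{Po} A. V. Pogorelov, \emph{The Minkowski Multidimensional Problem}, Winston, 1978.

\bibitem{QY} G. Qiu and J. Yan, \emph{Interior curvature estimates for the graphical scalar curvature equation in all dimensions}, arXiv:2609.02581.

\bibitem{Re} R. Reilly, \emph{Variational properties of functions of the mean curvatures for hypersurfaces in space forms}, J. Differential Geom. 8 (1973).

\bibitem{Saf} M. V. Safonov, \emph{On the classical solution of nonlinear elliptic equations of second order}, Izv. Akad. Nauk SSSR Ser. Mat. 52 (1988).

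\bibitem{San} M. Santilli, \emph{Normal bundle and Almgren's geometric inequality for integral varifolds of bounded mean curvature}, Bull. Math. Sci. 10 (2020).

\bibitem{SUW} W. Sheng, J. Urbas and X.-J. Wang, \emph{Interior curvature bounds for a class of curvature equations}, Duke Math. J. 123 (2004).

\bibitem{SS} Z. Sui and W. Sun, \emph{Lipschitz continuous hypersurfaces with prescribed curvature and asymptotic boundary in hyperbolic space}, arXiv:2010.03479.

\bibitem{SS2} Z. Sui and W. Sun, \emph{Smooth solutions to asymptotic Plateau type problem in hyperbolic space}, arXiv:2104.09751.

\bibitem{Tr83} N. S. Trudinger, \emph{Fully nonlinear, uniformly elliptic equations under natural structure conditions}, Trans. Amer. Math. Soc. 278 (1983).

\bibitem{Tr90} N. S. Trudinger, \emph{The Dirichlet problem for the prescribed curvature equations}, Arch. Rational Mech. Anal. 111 (1990).

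\bibitem{U88} J. Urbas, \emph{Regularity of generalized solutions of Monge--Amp\`ere equations}, Math. Z. 197 (1988).

\bibitem{U90} J. Urbas, \emph{On the existence of nonclassical solutions for two classes of fully nonlinear elliptic equations}, Indiana Univ. Math. J. 39 (1990).

\bibitem{U00} J. Urbas, \emph{An interior curvature bound for hypersurfaces of prescribed $k$-th mean curvature}, J. Reine Angew. Math. 519 (2000).

\bibitem{U03} J. Urbas, \emph{Monotonicity formulae and curvature equations}, J. Reine Angew. Math. 557 (2003).

\bibitem{WB} B. Wang, \emph{Hypersurfaces of constant higher order mean curvature in hyperbolic space with prescribed asymptotic boundary at infinity}, arXiv:2609.01565.

\bibitem{WX} X.-J. Wang, \emph{Interior gradient estimates for mean curvature equations}, Math. Z. 228 (1998).

\bibitem{Wh} B. White, \emph{Controlling area blow-up in minimal or bounded mean curvature varieties}, J. Differential Geom. 102 (2016).

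\bibitem{Zh} J. Zhou, \emph{A comparison Pogorelov estimate for graphical $\sigma_k$-curvature equations}, arXiv:2610.03062.

\end{thebibliography}

\end{document}
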